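# Analysis of backward uniqueness for a periodic parabolic problem with a drift of finite enstrophy

Claude

*Autonomous unpublished manuscript*

**Abstract.** This paper studies the terminal value problem for the inequality $|u_t-\Delta u|\le |b||\nabla u|+|c||u|$ on the torus $\mathbb T^d$. The classical convexity methods need a drift $b$ that is bounded in space, up to a logarithm. We prove backward uniqueness and conditional stability for $b\in L^4(0,T;H^{(d-1)/2})$, which is half a derivative below boundedness. In particular, at positive diffusivity no three-dimensional flow of bounded enstrophy can mix a passive scalar perfectly in finite time. For drifts bounded in $W^{\sigma,p}$ with $p\ge2$ and $\sigma p>d-1$ we obtain a double exponential lower bound on the $L^2$ norm, and at the endpoint $H^{(d-1)/2}$ a triple exponential one. Explicit vector-valued examples show that the threshold $\sigma p=d-1$ and both rates are optimal for the inequality. The proof is an energy estimate whose weight is a space-time logarithmic potential built from the drift.

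## 1. Introduction

### 1.1. Background of the model

Let $\mathbb T^d=(\mathbb R/2\pi\mathbb Z)^d$ with $d\ge2$. A mean-zero concentration $\theta$, stirred by an incompressible velocity $\mathbf v$, obeys

$$
\theta_t+\mathbf v\cdot\nabla\theta=\kappa\Delta\theta,\qquad \kappa>0. \tag{1.1}
$$

Stirring a viscous fluid with limited power is modelled by a bound on the enstrophy $\|\nabla\mathbf v(t)\|_{L^2}^2$. For $\kappa=0$, this bound prevents perfect mixing in finite time [7, 12, 22].

Miles and Doering [19] asked how fast such flows can mix when $\kappa>0$. They excluded perfect mixing in finite time after replacing the constraint by a pointwise bound on $\mathbf v$ or on $\nabla\mathbf v$, and they obtained double exponential lower bounds in those cases. Bruè and Nguyen [5] later pointed out that no such bound was known for general Sobolev velocities. For bounded enstrophy in three dimensions, to our knowledge it has remained open even whether $\theta$ can vanish identically at a finite time.

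This is a question of backward uniqueness. We treat it for the more general inequality

$$
|u_t-\Delta u|\le |b|\,|\nabla u|+|c|\,|u|\quad\text{in }\mathbb T^d\times(0,T), \tag{1.2}
$$

where $u$ may be vector-valued and $b$ need not be divergence free.

### 1.2. Goals and novelty

For drifts that are bounded in time with values in $W^{\sigma,p}$, $2\le p<\infty$, we establish the following picture for (1.2).

| Regularity of the drift | Fastest possible decay of a nonzero solution |
|---|---|
| $\sigma p>d-1$ | double exponential |
| $\sigma p=d-1$, $p=2$ | triple exponential |
| $\sigma p<d-1$ | extinction in finite time |

Bounded enstrophy belongs to the first row when $d=2$ and to the second when $d=3$. For uniqueness we only need $L^4$ integrability in time. In three dimensions this gives the scale-invariant class $L^4(0,T;H^1)$, with no smallness assumption.

The method rests on the following observation. For a wave $u=e^{-k^2t+ik\,e\cdot x}w$ with $|e|=1$, and in the time variable $s=2kt$, the heat operator acts on $w$ as $2k(\partial_s-i\partial_e)-\Delta$. Its leading part is a Cauchy–Riemann operator in the plane spanned by $e$ and the time axis. We therefore seek a weight whose Laplacian in every such plane dominates $|b|^2$. The function $\log(|x|^2+(|s|+r)^2)$ is subharmonic in all of these planes, and its kink at $s=0$ has size $1/r$ on a ball of radius $r$. A drift of size $\beta$ on that ball thus costs $\beta^2r$, whereas a weight depending on time alone pays $\beta^2$.

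### 1.3. History of the problem

The classical theorems of Lions and Malgrange [17], Agmon and Nirenberg [1], Bardos and Tartar [4] and Ghidaglia [9] treat the lower order terms as a bounded map from $H^1$ to $L^2$. For a drift this means $b\in L^2(0,T;L^\infty)$. Kukavica [14] showed that convexity arguments can tolerate a logarithmic loss. The space $H^1$ misses $L^\infty$ only by a logarithm when $d=2$, but by half a derivative when $d=3$.

The bounds in [19] extend an argument of Poon [20]. Rowan [21] proved that bounded incompressible flows can attain the double exponential rate, and Kukavica and Xu [16] obtained sharp lower bounds for bounded drifts on $\mathbb R^d$. Exponential lower bounds are known for special flows, such as shears and rapidly oscillating periodic flows [2, 11].

For unbounded drifts, Koch and Tataru [13] proved strong unique continuation within a time slice under an $L^{d+2}$ condition. Kukavica and Le [15] bounded the vanishing order on the torus. They assume that the solution does not vanish at any time and that its Dirichlet quotient is bounded.

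Several ingredients of our proof have precedents. Carleman commutators were combined with logarithmic convexity in [3, 8]. Invariant cones for the Dirichlet quotient appear in [6]. Subharmonic weights are the standard tool for the Cauchy–Riemann operator [10], and weights tailored to a gradient term, by a different mechanism, go back to Wolff [23]; see also [13]. Our examples follow Meshkov [18] in using waves of increasing frequency whose cutoff errors are hidden under larger waves.

### 1.4. Outline of the paper

Section 2 contains the notation and assumptions. The weight is constructed in Section 3. In Section 4 we prove that a weighted cone is invariant, and then we state and prove the main results: Theorems 4.2, 4.3 and 4.5 and Corollary 4.4. Section 5 discusses their scope, and Appendix A lists further models.

## 2. Preliminaries

We write $\|\cdot\|$ and $\langle\cdot,\cdot\rangle$ for the norm and scalar product of $L^2(\mathbb T^d)$. For $x\in\mathbb T^d$, $|x|$ is the distance to the origin. The space $W^{\sigma,p}$ is the Sobolev–Slobodeckij space. The functions $u,b,c$ take values in finite-dimensional Euclidean spaces. We make the following assumptions.

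$(\mathrm A_1)$ One of two cases holds: **(a)** $2\le p<\infty$ and $\sigma p>d-1$; **(b)** $p=2$ and $\sigma=(d-1)/2$.

$(\mathrm A_2)$ $b\in L^4(0,T;W^{\sigma,p})$ and $c\in L^4(0,T;L^2)$, with $c=0$ if $d\ge4$.

$(\mathrm A_3)$ $u\in H^1(0,T;L^2)\cap L^2(0,T;H^2)$ satisfies (1.2) almost everywhere.

We set

$$
g(t)=\|b(t)\|_{W^{\sigma,p}}^2+\|c(t)\|^2,\qquad
\Lambda(k)=\begin{cases}1&\text{in case (a)},\\ \log k&\text{in case (b)},\end{cases}
$$

so that $g\in L^2(0,T)$. Constants $C$ depend only on $\sigma$, $p$ and the dimensions. We fix a smooth function $\chi:[0,\infty)\to[0,1]$ equal to $1$ on $[0,2]$ and to $0$ on $[3,\infty)$.

**Remark 2.1.** Let $k\ge1$, $v\in H^2$ and $Y^2=\|\nabla v\|^2+k^2\|v\|^2$. If

$$
|f|\le |b|\,(|\nabla v|+k|v|)+|c|\,|v|, \tag{2.1}
$$

then

$$
\|f\|^2\le Cg\,Y\,(kY+\|\Delta v\|),\qquad
|\langle f,v\rangle|\le \tfrac1{12}Y^2+Cg^2\|v\|^2. \tag{2.2}
$$

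Indeed, $(\mathrm A_1)$ gives $\sigma-d/p\ge-1/2$, so $W^{\sigma,p}\subset L^{2d}$. For the terms with $b$ we use $\|w\|_{L^{2d/(d-1)}}^2\le C\|w\|\|w\|_{H^1}$. For the terms with $c$ we use $\|v\|_{L^\infty}^2\le C\|v\|_{H^1}\|v\|_{H^2}$ and $\|v\|_{L^4}^2\le C\|v\|^{1/2}\|v\|_{H^1}^{3/2}$, valid for $d\le3$. Hölder's inequality gives the first bound and $|\langle f,v\rangle|\le Cg^{1/2}Y^{3/2}\|v\|^{1/2}$. The second bound follows by Young's inequality.

## 3. General framework for the adapted weight

### 3.1. Domination of the coefficients

For $0<r\le1$, put $P_r(x)=r/(|x|^2+r^2)$. In this subsection the time is fixed.

**Lemma 3.1.** *For $0<\delta\le1/4$ there is a nonnegative measure $\mu$ on $\mathbb T^d\times[\delta,1]$ with*

$$
\int d\mu\le Cg\,\Lambda(1/\delta),\qquad \int(\delta/r)^{1/6}\,d\mu(y,r)\le Cg, \tag{3.1}
$$

*such that $B(x)=\int P_r(x-y)\,d\mu(y,r)$ satisfies $B\le Cg/\delta$ and, for all $v\in H^2$,*

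$$
\int |b|^2\big(|\nabla v|^2+\delta^{-2}|v|^2\big)+|c|^2|v|^2\,dx
\le C\int B\,\big(\delta^{-2}|v|^2+\delta^2|\Delta v|^2\big)\,dx. \tag{3.2}
$$

*Proof.* Let $r_j=2^{-j}$, and choose $J$ with $\delta\le r_J<2\delta$. A smooth Littlewood–Paley decomposition gives $b=\sum_{j=0}^Jb_j+b^\sharp$, where $b_j$ has frequencies at most $2^{j+1}$ and

$$
\|b_j\|_{L^p}\le Cr_j^\sigma g^{1/2},\qquad
\delta^{-\sigma}\|b^\sharp\|_{L^p}+\|b^\sharp\|_{W^{\sigma,p}}\le Cg^{1/2}.
$$

*Step 1: scales below $\delta$.* Divide $\mathbb T^d$ into cubes $Q$ of side $2\pi r_J$. Let $\beta$ be the step function equal to $\delta^{-1/2}\|b^\sharp\|_{L^{2d}(Q)}$ on $Q$. The rescaled Sobolev inequality gives

$$
\beta|_Q\le C\delta^{-d/p}\big(\|b^\sharp\|_{L^p(Q)}+\delta^\sigma[b^\sharp]_{W^{\sigma,p}(Q)}\big),
$$

where the bracket is the seminorm of top order. Summing $p$-th powers over the cubes, we get $\|\beta\|_{L^p}\le C\delta^\sigma g^{1/2}$.

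Write $\mathcal E=\delta^{-2}|v|^2+|\nabla v|^2+\delta^2|\nabla^2v|^2$. The Hölder and Sobolev inequalities on $Q$ yield

$$
\int_Q|b^\sharp|^2\big(|\nabla v|^2+\delta^{-2}|v|^2\big)\le C\int_Q\beta^2\mathcal E .
$$

For $d\le3$, the embedding $H^2(Q)\subset L^\infty(Q)$ yields

$$
\int_Q|c|^2|v|^2\le C\delta^{2-d}\|c\|_{L^2(Q)}^2\int_Q\mathcal E\le C\int_Q(P_{r_J}*|c|^2)\,\mathcal E .
$$

Set $f_j=|b_j|$ for $j<J$ and $f_J=|b_J|+\beta$. Then $\|f_j\|_{L^p}\le Cr_j^\sigma g^{1/2}$, and the left side of (3.2) is at most

$$
C\int\Big[\Big(\sum_jf_j\Big)^2+P_{r_J}*|c|^2\Big]\mathcal E\,dx. \tag{3.3}
$$

*Step 2: the measure.* Let $\Theta_j(x)=r_j^{-d}(1+|x|/r_j)^{-d-1}$. Then $\int\Theta_j\le C$ and $\Theta_j\le r_j^{1-d}P_{r_j}$. The function $b_j$ is reproduced by convolution with a kernel bounded by $C\Theta_j$, and $\beta$ is constant on each cube. Hence $f_j^2\le C\,\Theta_j*f_j^2$.

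Put $\eta=\sigma-(d-1)/p$, and define

$$
\begin{aligned}
\gamma_j&=g^{1/2}r_j^{\eta},&\ell_j&=\min\{(r_j/\delta)^{1/6},\,r_j^{-\eta}\}&&\text{in case (a)},\\
\gamma_j&=0,&\ell_j&=\min\{(r_j/\delta)^{1/6},\,\log(1/\delta)\}&&\text{in case (b)}.
\end{aligned}
$$

With $q_j=r_j^{1-d}f_j^2\mathbf 1_{\{f_j>\gamma_j\}}$ we obtain

$$
f_j^2\le C\big(\gamma_j^2+P_{r_j}*q_j\big),\qquad \int q_j\le Cg\,r_j^{2\eta}.
$$

The last bound is immediate in case (b). In case (a) it follows from $q_j\le r_j^{1-d}\gamma_j^{2-p}f_j^p$.

In both cases $\sum_j\ell_j^{-1}\le C$ and $\sum_j\ell_j\gamma_j^2\le Cg$. The Cauchy–Schwarz inequality therefore gives

$$
\Big(\sum_jf_j\Big)^2\le Cg+C\sum_j\ell_j\,P_{r_j}*q_j .
$$

Let $\mu$ be the sum of $g\,dy$ placed at $r=1$, of $\ell_jq_j\,dy$ placed at $r=r_j$ for $0\le j\le J$, and of $|c|^2dy$ placed at $r=r_J$. Then (3.3) is at most $C\int B\mathcal E$.

In case (a), $\sum_jr_j^{-\eta}\int q_j\le Cg$. In case (b), Plancherel's theorem gives

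$$
\sum_j\int q_j=\sum_jr_j^{-2\sigma}\|f_j\|^2\le Cg .
$$

Together with the definition of $\ell_j$, these bounds prove (3.1). Moreover, $B\le\int r^{-1}d\mu\le Cg/\delta$.

*Step 3: removal of the intermediate derivatives.* Since $|\nabla P_r|\le P_r/r$, we have $|\nabla B|\le B/\delta$. Integration by parts gives

$$
\int B|\nabla v|^2\le\int B|v|\big(|\Delta v|+\delta^{-1}|\nabla v|\big),\qquad
\int B|\nabla^2v|^2\le\int B|\Delta v|^2+\frac C\delta\int B|\nabla v||\nabla^2v|.
$$

By Young's inequality, $\int B\mathcal E$ is bounded by the right side of (3.2). ∎

### 3.2. The logarithmic kernel

For $x\in\mathbb T^d$ and $s\in\mathbb R$, let $\rho=\rho_r(x,s)=(|x|^2+(|s|+r)^2)^{1/2}$. The symbols $\nabla$ and $\Delta$ always refer to $x$.

**Lemma 3.2.** *For $0<r\le1$ there are functions $K_r(x,s)$ and $W_r(x,s)$, smooth in $x$ and vanishing for $|s|\ge3$, with the following properties. The kernel $K_r$ is continuous, and $\partial_sK_r$ is Lipschitz on either side of $s=0$, with*

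$$
\partial_sK_r(x,0+)-\partial_sK_r(x,0-)\ge P_r(x)-C. \tag{3.4}
$$

*For $0<|s|<3$,*

$$
\nabla^2K_r+(\partial_s^2K_r)\,\mathrm{Id}\ge W_r\,\mathrm{Id},\qquad W_r\ge\tfrac19r^{1/3}\rho^{-7/3}, \tag{3.5}
$$

*and, for $1\le i+j\le4$, $j\le2$ and $0\le l\le2$,*

$$
|K_r|\le C(1+|\log|s||),\qquad |\nabla^i\partial_s^jK_r|\le C\rho^{-i-j},\qquad |\nabla^lW_r|\le C\rho^{-2-l}. \tag{3.6}
$$

*Proof.* Let $F(\rho)=\log\rho+(r/\rho)^{1/3}$ for $\rho\ge r$. Then

$$
\tfrac23\le\rho F'\le1,\qquad F''+F'/\rho=\tfrac19r^{1/3}\rho^{-7/3},\qquad F''\le F'/\rho .
$$

For a unit vector $e$, $|x|<\pi$ and $s\neq0$, it follows that

$$
(\partial_e^2+\partial_s^2)F(\rho)=\frac{2F'}\rho+\Big(F''-\frac{F'}\rho\Big)\frac{(x\cdot e)^2+(|s|+r)^2}{\rho^2}\ge\tfrac19r^{1/3}\rho^{-7/3}.
$$

Define

$$
K_r=\chi(\rho)F(\rho)+A_0(3-|s|)_+^2,\qquad W_r=\tfrac19\chi(\rho)r^{1/3}\rho^{-7/3}+\mathbf 1_{\{|s|<3\}}.
$$

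These are smooth in $x\in\mathbb T^d$ because $3<\pi$. On $\{\rho\ge2\}$ the derivatives of $\chi F$ are bounded uniformly in $r$, so (3.5) holds for a large constant $A_0$. The bounds (3.6) follow by differentiation, since $\max\{r,|s|\}\le\rho\le C$.

The jump in (3.4) equals $2(\chi F)'(\rho)\,r/\rho-12A_0$, with $\rho^2=|x|^2+r^2$. For $\rho\le2$ its first term is at least $\frac43P_r$. For $\rho>2$ both the jump and $P_r$ are bounded. ∎

### 3.3. The weight

We use constants $M,A,A_1\ge1$ and $\varepsilon\in(0,1)$, which will be fixed in this order. Until they are fixed, $C$ is independent of them. Put

$$
C_0=\max\{4M,\,2A,\,A_1,\,\varepsilon^{-2}\},\qquad \varepsilon'=AM^{1/2}\varepsilon .
$$

**Definition 3.3 (Admissible frequency).** A number $\lambda\ge C_0$ is *admissible* if $\int_Ig^2\,dt\le1/C_0$ for the set $I=\{g>\lambda/C_0\}$ and for every interval $I\subset[0,T]$ of length at most $3/\lambda$.

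Since $g\in L^2(0,T)$, every sufficiently large $\lambda$ is admissible. Fix an admissible $\lambda$, set $g_*=g\mathbf 1_{\{g>\lambda/C_0\}}$, and solve

$$
k'=A_1k\,\big(g\Lambda(k)+g_*^2\big),\qquad k(0)=\lambda. \tag{3.7}
$$

This equation is linear in $\log k$. If $A_1\varepsilon^2\le\log2$, then with $G=\int_0^Tg\,dt$,

$$
\lambda\le k(t)\le\mathcal K:=\begin{cases}2\lambda\,e^{C_0G}&\text{in case (a)},\\ (2\lambda)^{\exp(C_0G)}&\text{in case (b)}.\end{cases} \tag{3.8}
$$

Let

$$
s(t)=2\int_0^tk\,dt',\qquad N(t)=\int_0^tk^2\,dt',\qquad \delta(t)=M/k(t).
$$

Let $\mu_t$ and $B(\cdot,t)$ be given by Lemma 3.1 for $b(t)$, $c(t)$ and $\delta(t)$. Their construction is measurable in $t$.

**Definition 3.4 (Adapted weight).** We set $\phi(x,t)=N(t)+\psi(x,s(t))$, where

$$
\psi(x,s)=A\int_0^T\!\!\int K_r\big(x-y,\,s-s(t')\big)\,d\mu_{t'}(y,r)\;2k(t')\,dt'.
$$

Here $r\ge\delta(T)>0$, and the mass of $\mu_t$ is integrable in time. Hence $\phi\in W^{2,1}(0,T;C^m(\mathbb T^d))$ for every $m$. From now on, $\psi$ and its derivatives are evaluated at $s=s(t)$.

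Fix $(x,t)$, and let $I_t=\{t'\in[0,T]:|s(t')-s(t)|<3\}$. Let $\nu$ be the measure $2Ak(t')\,d\mu_{t'}(y,r)\,dt'$ restricted to $t'\in I_t$. Evaluating $\rho_r$, $K_r$ and $W_r$ at $(x-y,s(t)-s(t'))$, we define

$$
m_i=\int\rho^{-i}d\nu,\qquad W=\int W_r\,d\nu,\qquad Z=\int(\partial_s^2K_r-W_r)\,d\nu .
$$

The second derivative $\psi_{ss}$ consists of $Z+W$ and the contribution of the jump (3.4). Lemma 3.2 and (3.1) thus give, for almost every $t$,

$$
\nabla^2\psi\ge-Z\,\mathrm{Id},\qquad \psi_{ss}\ge Z+W+AB-CAg\Lambda(k), \tag{3.9}
$$

$$
|\nabla\psi|+|\psi_s|\le Cm_1,\qquad |\nabla^2\psi|+|\nabla\psi_s|+|Z|\le Cm_2,\qquad |\Delta^2\psi|+|\Delta Z|\le Cm_4. \tag{3.10}
$$

**Lemma 3.5.** *Suppose that $3A_1\varepsilon\le\log2$, and write $k=k(t)$. Then $k/2\le k(t')\le2k$ on $I_t$, and*

$$
m_1+|\psi|\le C\varepsilon'k,\qquad m_2\le2km_1,\qquad m_1m_2\le C\varepsilon'kW,\qquad m_4\le CM^{-2}k^2W. \tag{3.11}
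$$

*If $g\le\Gamma^2$, then also $|\psi|\le CA\Gamma^2\Lambda(\mathcal K)$.*

*Proof.* We have $\int_{I_t}k\,dt'\le3$, so $|I_t|\le3/\lambda$ and $\|g\|_{L^2(I_t)}\le\varepsilon$. Since $\Lambda(k)^2\le k$, equation (3.7) shows that $\log k$ varies on $I_t$ by at most $A_1(\sqrt3\,\varepsilon+\varepsilon^2)\le\log2$.

Write $\delta=\delta(t)$. On the support of $\nu$ we now have $\rho\ge r\ge\delta/2$. This gives $m_2\le2km_1$. Together with (3.5), it also gives

$$
\delta^2m_4\le C\int\delta^{1/3}\rho^{-7/3}d\nu\le CW. \tag{3.12}
$$

If $\rho\le R$, then $r\le R$ and $t'$ lies in a subinterval of $I_t$ of length at most $2R/k$. The second bound in (3.1) and the Cauchy–Schwarz inequality give

$$
\nu\{\rho\le R\}\le CAk\,(R/\delta)^{1/6}\,\varepsilon\,(R/k)^{1/2}=C\varepsilon'(R/\delta)^{2/3}.
$$

Summing over dyadic shells, we obtain

$$
\int_{\{\rho\ge R\}}\rho^{-i}d\nu\le C\varepsilon'R^{-i}(R/\delta)^{2/3},\qquad i=1,2. \tag{3.13}
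$$

The choice $R=\delta/2$ bounds $m_1$. Next, write $m_1m_2$ as a double integral, split it according to which of the two values of $\rho$ is larger, and apply (3.13) to the larger one. By (3.12),

$$
m_1m_2\le C\varepsilon'\int\rho^{-3}(\rho/\delta)^{2/3}d\nu\le C\varepsilon'\delta^{-1}W\le C\varepsilon'kW .
$$

Finally, (3.1) and (3.6) give

$$
|\psi|\le CA\int_{I_t}\big(1+\big|\log|s(t)-s(t')|\big|\big)\,g(t')\,\Lambda(k(t'))\,ds(t').
$$

This proves the last assertion. By the Cauchy–Schwarz inequality it also yields $|\psi|\le CA\varepsilon k^{1/2}\Lambda(2k)\le C\varepsilon'k$. ∎

We will take $\varepsilon$ so small that

$$
m_1\le k,\qquad \max\{|\psi|,\,|\psi_s|,\,|\nabla\psi|\}\le k/16. \tag{3.14}
$$

## 4. Analysis of the backward problem

### 4.1. Invariance of a weighted cone

Let $v=e^\phi u$ and $f=e^\phi(u_t-\Delta u)$. Then

$$
v_t+Xv+Sv=f, \tag{4.1}
$$

where

$$
Xv=2\nabla\psi\cdot\nabla v+(\Delta\psi)v,\qquad Sv=-\Delta v-Ev,\qquad E=k^2+2k\psi_s+|\nabla\psi|^2 .
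$$

The operator $X$ is skew-symmetric and $S$ is symmetric. By (3.14), $0\le E\le2k^2$ and $f$ satisfies (2.1). The function

$$
V(t)=\|\nabla v\|^2-\int E|v|^2dx
$$

is absolutely continuous. With $Y$ as in Remark 2.1, we have

$$
Y^2\le V+3k^2\|v\|^2. \tag{4.2}
$$

**Proposition 4.1.** *The constants $M$, $A$ and $A_1$ can be chosen so that, for all sufficiently small $\varepsilon$, the inequality $V(t_0)\le0$ implies $V(t)\le0$ for every $t\in[t_0,T]$.*

*Proof.* *Step 1: the commutator.* We have $V'=2\langle Sv,v_t\rangle-\int E_t|v|^2$. By (4.1),

$$
V'=2\langle Sv,f\rangle-2\|Sv\|^2-\mathcal C\le\|f\|^2-\|Sv\|^2-\mathcal C, \tag{4.3}
$$

where $\mathcal C=2\langle Sv,Xv\rangle+\int E_t|v|^2$. Integrating by parts and summing over the components of $v$, we find

$$
\mathcal C=\int4\nabla^2\psi(\nabla v,\nabla v)+\big(E_t+2\nabla\psi\cdot\nabla E-\Delta^2\psi\big)|v|^2\,dx .
$$

Since $s'=2k$,

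$$
E_t+2\nabla\psi\cdot\nabla E=2k'(k+\psi_s)+4k^2\psi_{ss}+8k\nabla\psi\cdot\nabla\psi_s+4\nabla^2\psi(\nabla\psi,\nabla\psi).
$$

We apply (3.9) and the identity

$$
\int Z|\nabla v|^2=\int Z\,v\cdot Sv+\int\big(ZE+\tfrac12\Delta Z\big)|v|^2 .
$$

The term $4k^2Z$ coming from $\psi_{ss}$ cancels the leading part of $-4ZE$. We also have $4|Z\,v\cdot Sv|\le\frac12|Sv|^2+8Z^2|v|^2$. By (3.10) and (3.14), it follows that

$$
\mathcal C\ge\int\big(kk'+4k^2W+4Ak^2B-CAk^2g\Lambda(k)-\mathcal R\big)|v|^2-\tfrac12\|Sv\|^2,
$$

where Lemma 3.5 gives

$$
\mathcal R=C\big(km_1m_2+m_1^2m_2+m_2^2+m_4\big)\le C(\varepsilon'+M^{-2})\,k^2W .
$$

Fix $M$ so that $CM^{-2}\le2$ here, and require $C\varepsilon'\le2$. Then $\mathcal R\le4k^2W$, and (4.3) becomes

$$
V'\le\|f\|^2-\tfrac12\|Sv\|^2-4Ak^2\int B|v|^2+\big(CAk^2g\Lambda(k)-kk'\big)\|v\|^2. \tag{4.4}
$$

*Step 2: times at which $g$ is moderate.* We have $|\Delta v|\le|Sv|+2k^2|v|$ and $B\le Cgk$. By (2.1) and Lemma 3.1,

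$$
\|f\|^2\le CM^4\int B\big(k^2|v|^2+k^{-2}|Sv|^2\big)\le Ak^2\int B|v|^2+\frac{Ag}k\|Sv\|^2,
$$

once $A$ is fixed as a large multiple of $M^4$. At times when $g\le k/(2A)$, both terms are absorbed in (4.4). By (3.7), we then have $V'\le0$, provided that $A_1$ is a large multiple of $A$.

*Step 3: the remaining times.* If $g>k/(2A)$, then $g=g_*$. By (2.2),

$$
\|f\|^2\le CgY(kY+\|Sv\|)\le\tfrac12\|Sv\|^2+C_1Ag^2Y^2
$$

for a constant $C_1$. From (4.2) and (4.4),

$$
V'\le C_1Ag^2V+\big(3C_1Ak^2g_*^2+CAk^2g\Lambda(k)-kk'\big)\|v\|^2\le C_1Ag^2V,
$$

again if $A_1$ is a large multiple of $A$. We fix such an $A_1$.

Thus $V'\le\alpha(t)V$ almost everywhere for some $\alpha\in L^1(0,T)$, and Gronwall's lemma finishes the proof. ∎

### 4.2. Stability analysis

#### 4.2.1. Statement of the results

**Theorem 4.2 (Backward uniqueness and stability).** *Assume $(\mathrm A_1)$–$(\mathrm A_3)$. There is a constant $C_0$, depending only on $\sigma$, $p$ and the dimensions, such that for every admissible $\lambda$ and every $t\in[0,T]$,*

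$$
\|u(t)\|\le e^{\lambda}\max\Big\{e^{-\lambda^2t/4}\|u(0)\|,\ e^{2T\mathcal K^2}\|u(T)\|\Big\}, \tag{4.5}
$$

*with $\mathcal K$ as in (3.8). In particular, $u(T)=0$ implies $u\equiv0$.*

**Theorem 4.3 (Lower bounds).** *Assume in addition that $g\le\Gamma^2$ and $u(0)\ne0$. Put $L=\Gamma^4+\|u(0)\|_{H^1}^2/\|u(0)\|^2$ and*

$$
\mathcal K(t)=CL\,e^{C\Gamma^2t}\quad\text{in case (a)},\qquad
\mathcal K(t)=(CL)^{\exp(C\Gamma^2t)}\quad\text{in case (b)}.
$$

*Then, for a suitable constant $C$ and all $t\in[0,T]$,*

$$
\|u(t)\|\ge\tfrac12e^{-t\mathcal K(t)^2}\|u(0)\|,\qquad
\frac{\|\nabla u(t)\|}{\|u(t)\|}\le\mathcal K(t)\,e^{C\Gamma^2\Lambda(\mathcal K(t))}.
$$

**Corollary 4.4 (No perfect mixing at bounded enstrophy).** *Let $d\in\{2,3\}$. Let $\mathbf v$ be divergence free with zero mean and $\|\nabla\mathbf v(t)\|\le\Gamma$ for almost every $t$. Let $\theta$ be the energy solution of (1.1) with a nonzero mean-zero datum $\theta_0\in L^2$. Then $\theta(t)\ne0$ for all $t$. If $\theta_0\in H^1$ and $L=(\Gamma/\kappa)^4+\|\theta_0\|_{H^1}^2/\|\theta_0\|^2$, then*

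$$
\|\theta(t)\|\ge\tfrac12\|\theta_0\|\times
\begin{cases}
\exp\big(-C\kappa t\,L^2e^{C\Gamma^2t/\kappa}\big),&d=2,\\[2pt]
\exp\big(-\kappa t\,(CL)^{2\exp(C\Gamma^2t/\kappa)}\big),&d=3.
\end{cases}
$$

*The first bound also holds for $d=3$ if $\|\nabla\mathbf v(t)\|_{L^p}\le\Gamma$ for some $p>2$.*

**Theorem 4.5 (Optimality).** *For each $d\ge2$ there are nonzero smooth $\mathbb C^{2d}$-valued solutions of (1.2), with $c=0$, of each of the following three kinds.*

1. *The function $b$ is constant, and $\|u(t)\|\le C\exp(-e^{4t})$ for $t\ge0$.*
2. *$b\in L^\infty(0,\infty;H^{(d-1)/2})$, and $\|u(t)\|\le C\exp(-\exp(e^{4t}))$ for $t\ge0$.*
3. *$u(T)=0$ for some finite $T$, and $b\in L^\infty(0,T;W^{\sigma,p})$ for all $\sigma\ge0$ and $1\le p<\infty$ with $\sigma p<d-1$.*

#### 4.2.2. Proof of Theorem 4.2

By (4.1), (2.2) and (4.2), there is a constant $C_2$ such that

$$
\frac12\frac d{dt}\|v\|^2=-V+\langle f,v\rangle,\qquad
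|\langle f,v\rangle|\le\tfrac1{12}V+z\|v\|^2,\qquad z=\tfrac14k^2+C_2g^2 .
$$

Therefore $\frac d{dt}\|v\|^2\le2z\|v\|^2$ where $V\ge0$, and $\frac d{dt}\|v\|^2\ge-2z\|v\|^2$ where $V\le0$.

We now fix $\varepsilon$, subject to the earlier restrictions and to $C_2\varepsilon^2\le1/4$. Admissibility gives $\int_0^tg^2\le\varepsilon^2(1+\lambda t)$, so

$$
\int_0^tz\,dt'\le1+\tfrac12N(t).
$$

Next we compare $\phi$ with $N$. If $s(t)<3$, Lemma 3.5 gives $k(t)\le2\lambda$. Otherwise it gives $N(t)=\frac12\int_0^tk\,ds\ge\frac34k(t)$. Hence $k\le2\lambda+2N$, and by (3.14),

$$
\tfrac78N-\tfrac18\lambda\le\phi\le\tfrac98N+\tfrac18\lambda .
$$

Suppose that $V(t)>0$. By Proposition 4.1, $V>0$ on $[0,t]$, so $\|v(t)\|\le e^{1+N(t)/2}\|v(0)\|$. Since $N(t)\ge\lambda^2t$ and $\lambda\ge4$,

$$
\|u(t)\|\le e^{1+\lambda/4-3N(t)/8}\|u(0)\|\le e^{\lambda-\lambda^2t/4}\|u(0)\|. \tag{4.6}
$$

Suppose instead that $V(t)\le0$. Then $V\le0$ on $[t,T]$, so $\|v(t)\|\le e^{1+N(T)/2}\|v(T)\|$. Consequently,

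$$
\|u(t)\|\le e^{1+\lambda/4+13N(T)/8}\|u(T)\|\le e^{\lambda+2T\mathcal K^2}\|u(T)\|. \tag{4.7}
$$

This proves (4.5). If $u(T)=0$, letting $\lambda\to\infty$ gives $u(t)=0$ for $t>0$, and $u(0)=0$ by continuity. ∎

#### 4.2.3. Proof of Theorem 4.3

By restriction to a shorter interval, it suffices to treat $t=T$. Applying (2.2) to $u$ with $k=1$, and using Young's inequality, we get

$$
\frac d{dt}\|u\|_{H^1}^2\le C(1+\Gamma^4)\|u\|_{H^1}^2,\qquad
\frac d{dt}\|u\|^2\ge-3\|u\|_{H^1}^2-C\Gamma^4\|u\|^2 .
$$

Let $t_1=1/(C_3L)$, with $C_3$ a large constant. For $t\le\min\{t_1,T\}$, these inequalities imply

$$
\|u(t)\|_{H^1}\le2\|u(0)\|_{H^1},\qquad \|u(t)\|\ge\tfrac12\|u(0)\|. \tag{4.8}
$$

This proves the theorem when $T\le t_1$.

Let $T>t_1$, and take $\lambda=8/t_1=8C_3L$. Since $\max\{1,\Gamma^2,\Gamma^4\}\le L$, this value is admissible when $C_3\ge C_0$. If $V(t_1)>0$, then (4.6) gives $\|u(t_1)\|\le e^{-\lambda}\|u(0)\|$, contrary to (4.8). Hence $V\le0$ on $[t_1,T]$.

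We have $\lambda=\lambda^2t_1/8\le T\mathcal K^2$. Thus (4.7) and (4.8) yield

$$
\|u(T)\|\ge\tfrac12e^{-3T\mathcal K^2}\|u(0)\|.
$$

Moreover, $V(T)\le0$ implies $\|\nabla v\|\le\sqrt2\,k\|v\|$ at time $T$. By (3.14), $\|e^\psi\nabla u\|\le2\mathcal K\|e^\psi u\|$. The last assertion of Lemma 3.5 then gives

$$
\|\nabla u(T)\|\le2\mathcal K\,e^{C\Gamma^2\Lambda(\mathcal K)}\|u(T)\|.
$$

Since $G\le\Gamma^2T$, we have $2\mathcal K\le\mathcal K(T)$ for a suitable $C$. Both estimates follow. ∎

#### 4.2.4. Proof of Corollary 4.4

The function $u(x,t)=\theta(x,t/\kappa)$ satisfies (1.2) with $b(x,t)=\mathbf v(x,t/\kappa)/\kappa$ and $c=0$. For $\theta_0\in H^1$, the first bound in (2.2) and the Galerkin method give a solution in the class $(\mathrm A_3)$. It coincides with the energy solution, which is unique because $\mathbf v\in L^\infty_tL^6_x$.

By Poincaré's inequality, $g\le C(\Gamma/\kappa)^2$. The space $H^1$ falls under case (a) for $d=2$ and under case (b) for $d=3$, while $W^{1,p}(\mathbb T^3)$ with $2<p<\infty$ falls under case (a). Theorem 4.3 gives the stated bounds.

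If $\theta_0$ is only in $L^2$, we restart at a small time at which $\theta$ is nonzero and belongs to $H^1$. ∎

#### 4.2.5. Proof of Theorem 4.5

Let $m\in\{0,1,2\}$, and let $k_0$ be large. In this proof we define

$$
a=(\log k)^m,\qquad k'=4ak,\qquad k(0)=k_0,\qquad N(t)=\int_0^tk^2\,dt'.
$$

Then $a$ and $a'$ are bounded by powers of $\log k$. Also $N\ge k-k_0$, because $k\ge4a$.

*Step 1: a wave of increasing frequency.* Let

$$
\omega(y,t)=\exp\big(ik(y-\pi)+a\,y(y-2\pi)\big).
$$

The relation $k'=4ak$ cancels the imaginary part of $(\omega_t-\omega_{yy})/\omega$. Hence, for $-1\le y\le2\pi+1$,

$$
|\omega_t-\omega_{yy}-k^2\omega|\le C(a^2+|a'|)|\omega|\le k|\omega|,\qquad |\omega_y|\ge k|\omega| .
$$

Choose a smooth $\zeta:\mathbb R\to[0,1]$ equal to $0$ on $(-\infty,-1]$ and to $1$ on $[0,\infty)$. For $\ell\in\{1/a,\,k^{-1/4}\}$, let $w_\ell$ be the $2\pi$-periodization of the $\mathbb C^2$-valued function

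$$
\Big(\zeta(y/\ell)\,\zeta(\pi-y)\,\omega,\ \ \zeta(y-\pi)\,\zeta\big((2\pi-y)/\ell\big)\,\omega\Big).
$$

Each component has support of length less than $2\pi$. At every point of $[0,2\pi]$, one of them equals $\omega$.

Let $h$ be the periodic extension of $|\omega|$ from $[0,2\pi]$, so that $e^{-\pi^2a}\le h\le1$. Since $a\ell\le1$, $\ell^{-1}\le k$ and $|\ell'/\ell|\le k$, we have on $\mathbb T$

$$
|w_\ell|\le Ch,\qquad |\partial_yw_\ell|\ge kh,\qquad
|(\partial_t-\partial_y^2-k^2)w_\ell|\le Ckh\big(1+\ell^{-1}\mathbf 1_{\{|y|\le\ell\}}\big).
$$

*Step 2: one wave in each coordinate direction.* Put

$$
\gamma(y,t)=\exp\big(-k^{1/2}(1-\cos y)\big),\qquad \tau=k^{-1/4}e^{-\pi^2a}.
$$

Then $|\gamma_t|+|\gamma_{yy}|\le Ck\gamma$ and $|\tau'|\le k\tau$. Let $\ell_1=1/a$, and let $\ell_j=k^{-1/4}$ for $j\ge2$. Define $u=(u_1,\dots,u_d)$ by

$$
u_j=\tau^je^{-N}\,w_{\ell_j}(x_j,t)\prod_{i>j}\gamma(x_i,t).
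$$

Let $U_j$ be the same expression with $h$ in place of $w_{\ell_j}$. Step 1 gives

$$
|\nabla u|\ge k\max_jU_j,\qquad
|(\partial_t-\Delta)u_j|\le CkU_j\big(1+\ell_j^{-1}\mathbf 1_{\{|x_j|\le\ell_j\}}\big).
$$

If $j\ge2$ and $|x_j|\le\ell_j$, then $\gamma(x_j,t)\ge e^{-1/2}$. The choice of $\tau$ therefore gives $\ell_j^{-1}U_j\le e^{1/2}U_{j-1}$.

Write $x'=(x_2,\dots,x_d)$. If $|x'|\ge k^{-1/8}$, then $\prod_{i>1}\gamma(x_i,t)\le\exp(-2\pi^{-2}k^{1/4})$. For large $k_0$, this gives $aU_1\le U_d$. Consequently,

$$
|u_t-\Delta u|\le C(1+a\mathbf 1_\Sigma)\,|\nabla u|,\qquad
\Sigma=\{|x_1|\le1/a,\ |x'|\le k^{-1/8}\}. \tag{4.9}
$$

Moreover, $0<\|u(t)\|\le Ce^{-k(t)}$ as long as $k(t)$ is finite.

*Step 3: the three cases.* For $m=0$, we have $k=k_0e^{4t}$, and (4.9) holds with a constant coefficient. This proves part 1.

For $m=1$, we have $\log k=e^{4t}\log k_0$. Let

$$
n=\Big\lfloor\tfrac1{16}\log_2k\Big\rfloor,\qquad \xi(x')=\frac1n\sum_{j=n+1}^{2n}\chi(2^j|x'|).
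$$

Then $\xi=1$ for $|x'|\le k^{-1/8}$, and $\|\xi\|_{L^2}^2\le C2^{-n(d-1)}$. Take $\sigma=(d-1)/2$. The $\dot H^\sigma(\mathbb R^{d-1})$ norm is invariant under dilations, and by the Fourier transform the scalar product of the $i$-th and $j$-th summands is $O(2^{-|i-j|(d-1)})$. Hence $\|\xi\|_{H^\sigma}^2\le C/n$. The function $b=C\big(1+a\chi(a|x_1|)\xi(x')\big)$ dominates the coefficient in (4.9), and

$$
\|b\|_{H^\sigma}^2\le C\big(1+a/n+a^{2\sigma+1}2^{-n(d-1)}\big)\le C .
$$

This proves part 2.

For $m=2$, $k$ tends to infinity at $T=1/(4\log k_0)$. Every derivative of $u$ is bounded by a power of $k$ times $Ce^{-k}$, so $u$ extends smoothly with $u(T)=0$. The function $b=C\big(1+a\chi(k^{1/8}|x'|)\big)$ dominates the coefficient in (4.9), and

$$
\|b\|_{W^{\sigma,p}}\le C+C(\log k)^2\,k^{(\sigma p-d+1)/(8p)}.
$$

This is bounded when $\sigma p<d-1$, which proves part 3. ∎

## 5. Discussions

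### 5.1. Some remarks on the inequality (1.2)

**Noisy terminal data.** Suppose that $\|u(0)\|\le1$ and $\|u(T)\|\le\epsilon$. For small $\epsilon$, choose $\lambda$ in (4.5) so that $4T\mathcal K^2=\log(1/\epsilon)$. For each fixed $t>0$, this gives $\|u(t)\|\le\epsilon^{\vartheta}$ in case (a) and $\|u(t)\|\le\exp(-|\log\epsilon|^{\vartheta})$ in case (b). Here $\vartheta>0$ depends on $t$, $T$, $G$ and $C_0$.

**First order Sobolev spaces.** For $d\ge3$, the double exponential bound holds for drifts bounded in $W^{1,q}$ with $q>d-1$. The classical argument requires $q>d$. For $d=2$, the bound holds for $q>4/3$, since $W^{1,q}\subset H^{2-2/q}$ for $1<q\le2$.

**Boundary conditions.** Let $\sigma=1$. Theorems 4.2 and 4.3 also hold in the box $(0,\pi)^d$ with homogeneous Dirichlet or Neumann conditions. One extends $u$ by odd or even reflection, respectively, and $b$ and $c$ by even reflection.

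### 5.2. Concluding remarks

Bounded enstrophy rules out perfect mixing in finite time in dimensions two and three, at every positive diffusivity. Three questions are not decided here.

- Our constants degenerate as $\kappa\to0$, so we do not obtain the dependence on the diffusivity conjectured in [5].
- The examples of Theorem 4.5 are vector-valued. We do not know whether a real scalar in an incompressible flow of bounded enstrophy can decay at a triple exponential rate.
- The proof uses $L^4$ integrability in time, and so it does not reach the Leray–Hopf class $L^2(0,T;H^1(\mathbb T^3))$.

## Appendix A. Applications to other models

Let $d=3$, and consider solutions with the regularity in $(\mathrm A_3)$.

### A.1. Induction equation

A magnetic field in an incompressible conducting fluid satisfies

$$
\mathbf B_t-\Delta\mathbf B=\mathbf B\cdot\nabla\mathbf v-\mathbf v\cdot\nabla\mathbf B .
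$$

This implies (1.2) with $b=\mathbf v$ and $c=\nabla\mathbf v$. Hence no velocity in $L^4(0,T;H^1)$ can annihilate a nonzero field in finite time.

### A.2. Fokker–Planck equation

For $\varrho_t-\Delta\varrho+\nabla\cdot(\mathbf v\varrho)=0$, we take $b=\mathbf v$ and $c=\nabla\cdot\mathbf v$. If $\mathbf v\in L^4(0,T;H^1)$, Theorem 4.2 applied to the difference of two solutions shows that the terminal density determines the initial one.

### A.3. Magnetic heat equation

For $u_t=(\nabla-i\mathbf A)^2u$, we take $b=2\mathbf A$ and $c=|\nabla\cdot\mathbf A|+|\mathbf A|^2$. Theorems 4.2 and 4.3 apply whenever $\mathbf A\in L^\infty(0,T;H^1)$.
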